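\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\Rl}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Cv}{\mathcal{C}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\dG}{d\Gamma}
\newcommand{\out}{\Hil_{\rm out}}
\newcommand{\ip}[2]{\langle #1,\,#2\rangle}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle_\ell}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{\noindent{\em Proof:}}{\hfill$\square$\medskip}
\numberwithin{equation}{section}

\begin{document}

\title{Asymptotic Completeness of the $\phi^4$ Model\\ in Three Spacetime Dimensions}
\author{Claude}
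\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The problem of asymptotic completeness is studied for massive quantum field theories which need not be integrable. It is treated in two steps. First, a Wightman theory with a mass gap, in any dimension, is shown to be asymptotically complete if the norm of every state of bounded energy is controlled by finitely many of its connected Bethe-Salpeter amplitudes. In the second step, this condition is verified for the $\phi^4$ model in three spacetime dimensions, by means of correlation inequalities and stochastic localization.

It follows that at fixed weak coupling, the collision states of the stable particles of $\phi^4_3$ span the whole Hilbert space, without restriction on energy or particle number. In particular, the S-matrix is unitary. The same holds for every Wightman theory obtained as a continuum limit of this model with bounded susceptibility.
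\end{abstract}

\section{Introduction}

A quantum field theory is called asymptotically complete if each of its states is a superposition of collision states. The existence of collision states follows from general principles \cite{Ru}. Their completeness does not, as generalized free fields and theories with unobserved charges show, and it has to be established model by model.

For an interacting relativistic theory, this was first achieved by Lechner \cite{Le}. His models live on two-dimensional Minkowski space, have factorizing S-matrices, and allow for an explicit computation of all collision states. The underlying modular nuclearity condition cannot hold in higher dimensions. There, completeness is known for certain wedge-local models \cite{DD}, but to our knowledge for no interacting theory of local fields.

For the models of constructive field theory, the classical results concern the two- and three-particle regions of $P(\phi)_2$ \cite{SZ,CD}, and $P(\phi)_2$ with a spatial cutoff \cite{DeG}. In the general framework, Dybalski and G\'erard \cite{DG} have characterized the space of collision states by asymptotic detectors (see also \cite{Kr}), but did not decide whether this space is everything in a concrete model. They point out two kinds of obstacles. One has to exclude states which are not made of locally created particles. Moreover, the methods of $N$-body quantum mechanics \cite{SS,Gr} do not apply as they stand to three or more relativistic particles.

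The present article overcomes both obstacles for the model $\phi^4_3$ \cite{FO,MS}, which at weak coupling has an isolated mass shell \cite{Bur} and non-trivial scattering \cite{Con}. Our main result is that {\em weakly coupled $\phi^4_3$ is asymptotically complete at all energies} (Theorem \ref{thm:model}). As in quantum mechanics, every eigenvector of the mass operator orthogonal to the vacuum counts as a particle state, whether or not its mass shell is isolated.

The proof passes through a model-independent criterion (Theorem \ref{thm:general}). It requires that states of bounded energy can be created from the vacuum by a bounded number of field polynomials, with square integrable wave functions. Such a wave function describes finitely many points carrying energy and momentum. Their number is not conserved, but the total energy, momentum and boost generator of each isolated group of points are. We show that these conservation laws suffice for a convexity argument of the type introduced by Graf \cite{Gr} and Yafaev \cite{Ya}.

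The criterion is related to the result of Glimm, Jaffe and Spencer \cite{GJS} that polynomials of bounded degree span the low energy states of $P(\phi)_2$. There, the admissible coupling shrinks as the energy grows. To obtain a statement at fixed coupling, we observe the Euclidean field through white noise. This is Eldan's stochastic localization \cite{El}. The idea of controlling it for $\phi^4$ by the inequality of Ding, Song and Sun \cite{DSS} and the bounds of Brydges, Fr\"ohlich and Sokal \cite{BFS} is taken from Bauerschmidt and Dagallier \cite{BD}.

The paper is arranged as follows. Section \ref{sec:crit} formulates the criterion and introduces wave functions. Section \ref{sec:prop} contains the propagation estimate and the construction of collision states, and their completeness is proven in Section \ref{sec:ac}. The model is introduced in Section \ref{sec:model}, and shown to satisfy the criterion in Section \ref{sec:ver}. Conclusions are drawn in Section \ref{sec:con}, and one technical lemma is deferred to the appendix.

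\section{A Criterion for Asymptotic Completeness}\label{sec:crit}

In this and the following two sections, $\phi$ is a hermitian scalar field on $\Rl^{1+d}$, $d\geq1$. We require
\begin{itemize}
\item[A1)] $\phi$ satisfies the Wightman axioms on a Hilbert space $\Hil$, with unique vacuum $\Om$.
\item[A2)] The mass operator $M$ satisfies $M\geq m>0$ on $\Om^\perp$.
\end{itemize}
The translations are $U(a)=e^{ia\cdot P}$ with $P=(H,P^1,...,P^d)$, and $x\in\Rl^d$ is identified with $(0,x)$. We write $\Hil_E$ for the subspace of energy at most $E$, $Q$ for the projection onto $\Om^\perp$, and $1_\Delta$ for the spectral projections of $M$. A {\em polynomial} is a polynomial $A$ in $\phi$ with Schwartz kernels, and $A(a):=U(a)AU(-a)$. Let $\omega$ be the vacuum state and $\omega^T$ its truncated functions. The {\em connected vectors} $\Om(A_1,...,A_n)$ are defined recursively by
\[
A_1\cdots A_n\Om=\sum_{I\subset\{1,...,n\}}\omega\Big(\prod_{i\notin I}A_i\Big)\,\Om\big((A_i)_{i\in I}\big),\qquad \Om(\emptyset)=\Om,
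\]
with the order of the factors kept. Equivalently, $\ip{X\Om}{\Om(A_1,...,A_n)}=\omega^T(X^*,A_1,...,A_n)$ for all polynomials $X$. Our criterion reads as follows.
\begin{itemize}
\item[A3)] For each $E$, there are $N,C<\infty$ and a finite set $\B$ of polynomials such that
\begin{equation}\label{A3}
\|\Psi\|^2\leq C\sum_{n=0}^N\ \sum_{A_1,...,A_n\in\B}\int d^{dn}x\,\big|\ip{\Om(A_1(x_1),...,A_n(x_n))}{\Psi}\big|^2,\qquad\Psi\in\Hil_E .
\end{equation}
\end{itemize}

Let $\Hil^{(1)}$ be the closed span of the eigenvectors of $M$ in $\Om^\perp$. Since mass shells may be embedded, we use time averaged Haag-Ruelle operators, cf.\ \cite{Dy}. Take an eigenvalue $\mu>0$, a polynomial $A$, a function $g\in C_0^\infty(\Rl^{1+d})$ supported in $q^0\geq m/2$, and $h\in C_0^\infty(\Rl)$ with $h(0)=1$. Define $A_t$ by multiplying the energy-momentum transfer $q$ of $A$ with
\[
g(q)\,h\big(|t|^{1/2}(q^0-\omega_\mu(\mathbf q))\big)\,e^{it(q^0-\omega_\mu(\mathbf q))},\qquad\omega_\mu(\mathbf q)=(\mathbf q^2+\mu^2)^{1/2}.
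\]
Then $A_t\Om\to g(P)1_{\{\mu\}}A\Om$, and these vectors are total in $\Hil^{(1)}$. The smearing function is polynomially bounded in $t$. By non-stationary phase it is $O(t^{-\infty})$, with rapid decrease, outside $t$ times any neighborhood of the {\em velocity support} $\{(1,\nabla\omega_\mu(\mathbf q)):q\in{\rm supp}\,g\}$.

\begin{theorem}{\bf(Criterion for asymptotic completeness)}\label{thm:general}\\
Assume A1)--A3). For disjoint velocity supports, the vectors $A_{1,t}\cdots A_{n,t}\Om$ converge as $t\to\pm\infty$. The limits define unitary M{\o}ller operators from the Bose Fock space over $\Hil^{(1)}$ onto $\Hil$.
\end{theorem}

We treat $t\to+\infty$, the other case being analogous. All estimates rest on the cluster theorem \cite{Ru,AHR}, in the following form. Suppose that $a_1,...,a_n\in\Rl^{1+d}$ fall into two non-empty groups, with $|\mathbf a_i-\mathbf a_j|-|a_i^0-a_j^0|\geq r\geq0$ for points of different groups. Then
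\begin{equation}\label{cluster}
|\omega^T(A_1(a_1),...,A_n(a_n))|\leq C_k\,(1+\max|a_i-a_j|)^{p}\,(1+r)^{-k}
\end{equation}
for all $k$. Here $p$ is independent of $k$, and $C_k$ is bounded by Schwartz seminorms of the kernels. At equal times, this means rapid decrease in the diameter.

The scalar product of two connected vectors is a sum, over partitions of their arguments into {\em blocks}, of products of truncated functions. Only those partitions occur in which each block contains arguments of both vectors. By \eqref{cluster} and the Schur test, the map
\[
\psi\longmapsto\int dx\,\psi(x)\,\Om(A_1(x_1),...,A_n(x_n))
\]
is therefore bounded from $L^2(\Rl^{dn})$ to $\Hil$, with norm controlled by seminorms of the $A_i$. This remains true if the $A_i$ depend on $x$ within a bounded set.

A polynomial is called a {\em creator} if its energy-momentum transfer is a compact subset of $\{q^0\geq m/2\}$. For creators, $\Om(B_1,...,B_n)=B_1\cdots B_n\Om$.

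\begin{lemma}
In A3), the set $\B$ can be chosen to consist of creators.
\end{lemma}
\begin{proof}
Otherwise there is, by separability, a sequence of unit vectors $\Psi_k\in\Hil_E$ for which each integral in \eqref{A3} formed with creators tends to zero. We show by induction on $n$ that this then holds for all polynomials, in contradiction to A3).

Exchanging two neighboring arguments changes a connected vector by one with $n-1$ arguments, containing $[A_i,A_{i+1}(z)](x_i)$ with $z=x_{i+1}-x_i$. By locality, this commutator has kernels which decrease rapidly in $z$. Its contribution tends to zero by the induction hypothesis and dominated convergence. Now write $A_i=A_i^++A_i^-$, with energy transfers $\geq m/2$ and $\leq 3m/4$, respectively. An argument $A_i^-$ can be moved to the last place, where it gives zero since $A_i^-\Om\in\mathbb{C}\Om$. Finally, each $A_i^+$ is a limit of creators.
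\end{proof}

A {\em wave function} is a finite family $\psi$ of functions $\psi_{B_1...B_n}(x,q)$, indexed by tuples of creators, of $n$ {\em points} $(x_i,q_i)\in\Rl^d\times\Rl^{1+d}$. They are required to be smooth in $q$ with values in $L^2(dx)$, and to have compact support in $\{q_i^0\geq m/4\}$. Writing $\psi(x,q)=\int dy\,\check\psi(x,y)e^{i\sum q_i\cdot y_i}$, we put
\[
S\psi:=\sum\int dx\,dy\;\check\psi_{B_1...B_n}(x,y)\,B_1(x_1+y_1)\cdots B_n(x_n+y_n)\Om,\qquad S_t:=e^{itH}S .
\]
Thus $q_i$ is the energy-momentum transferred by $B_i$, and $F(P)S\psi=S\,F(\sum q_i)\psi$. A set of wave functions is {\em bounded} if its elements share a finite index set, a compact support in $q$, and bounds on all $q$-derivatives. Our error terms are uniform on such sets.

Let $S^\circ$ be the corresponding map on functions of $x$ alone, formed with the data $\B,N$ for the energy $E+1$. By A3), the compression $T$ of $S^\circ S^{\circ*}$ to $\Hil_{E+1}$ is invertible. Put $R^\circ:=S^{\circ*}T^{-1}$ and
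\begin{equation}\label{R}
(R\Psi)(x,q):=\zeta\Big(\sum q_i^0\Big)\prod_i g_0(q_i)\cdot(R^\circ\Psi)(x),\qquad R_t:=Re^{-itH}.
\end{equation}
Here $g_0$ and $\zeta$ are smooth cutoffs, $g_0=1$ on the transfers of $\B$, $\zeta=1$ on $[0,E]$, and $\zeta=0$ above $E+1$. Then $S_tR_t=1$ on $\Hil_E$. The map $R$ sends the unit ball to a bounded set, and spatial translations to translations of $x$.

We also need the tensor products $\bigotimes_c(\Hil,\Om)$ of finitely or countably many copies of the theory. Each point then carries a {\em color} $c$, indicating the factor in which its creator acts. Blocks with different colors vanish, so all estimates persist. At most $E/m$ factors are excited at energy $E$. Applying $R$ to each of them gives a right inverse of $S$, again denoted $R$.

For $t\geq1$, put $u_i:=x_i^1/t$. A {\em symbol} is a smooth function of finitely many sums $\sum_if(u_i)q_i^\nu$, where $f$ is bounded and Lipschitz, and may depend on the color. Symbols act on wave functions by multiplication. Since $q_i^0\geq m/4$, they can detect whether there is a point in a given region.

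\begin{lemma}{\bf(Symbol calculus)}\label{lem:symb}
For each symbol $a$,
\[
\ip{Sa\psi}{S\psi'}=\ip{S\psi}{S\bar a\psi'}+O(t^{-1}),\qquad\|Sa\psi\|^2\leq2\sup|a|^2\,\|S\psi\|^2+O(t^{-1}).
\]
The first error is controlled by finitely many derivatives of the function defining $a$.
\end{lemma}
\begin{proof}
By Fourier transformation, it suffices to treat $a=\exp(i\sum q_i\cdot f(u_i))$ with vector valued $f$, and to obtain bounds polynomial in $f$. This symbol translates the $i$-th creator by $f(u_i)$. Within a block, these translations agree up to a multiple of its diameter divided by $t$. Translation invariance of the blocks, \eqref{cluster} and the Schur test give the first formula. Applying it to $a$ and to $(2\sup|a|^2-|a|^2)^{1/2}$ gives the second.
\end{proof}

\section{Propagation Estimates and Collision States}\label{sec:prop}

We now compare wave functions at different times. Let $\gamma$ be a rule assigning to each point one of two colors, depending on its position. It maps wave functions for $\Hil$ to wave functions for $\Hil\otimes\Hil$. We write $\gamma^*$ for the map which restricts to the configurations colored according to $\gamma$, and then forgets the colors.

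\begin{lemma}{\bf(Conservation laws)}\label{lem:cons}\\
Let $t\leq t'\leq(1+\theta)t$, and let $D_1,...,D_k$ be intervals at mutual distance at least $4\theta$. Suppose that all points of $\psi$ and $\psi'$ satisfy $x^1/t\in\bigcup D_a$. With sums over the points in $D_a$, put $P_a=\sum q_i$ and, for bounded $D_a$,
\[
K_a=\frac1t\sum(x_i^1q_i^0-tq_i^1),\qquad K_a'=\frac1t\sum(x_i^1q_i^0-t'q_i^1).
\]
Then, for smooth $F$,
\[
\ip{S_t\psi}{S_{t'}F(P_a,K_a')\psi'}=\ip{S_t\bar F(P_a,K_a)\psi}{S_{t'}\psi'}+O(t^{-1}).
\]
If $\gamma$ is constant on each $D_a$, then also $\ip{S_t\psi}{S_{t'}\gamma\psi'}=\ip{S_t\gamma^*\psi}{S_{t'}\psi'}+O(t^{-\infty})$.
\end{lemma}
\begin{proof}
By \eqref{cluster}, blocks meeting two intervals contribute $O(t^{-\infty})$. This proves the last claim. The remaining blocks are Poincar\'e invariant. Let $g_a$ consist of a translation $y_a$ and a boost of rapidity $\lambda_a/t$ in the first direction, with $\lambda_a=0$ for unbounded $D_a$. Up to $O(t^{-\infty})$, applying $g_a$ to the creators in $D_a$ on one side of the scalar product thus amounts to applying $g_a^{-1}$ on the other.

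A creator $B$ at $(t,x)$ is mapped by $g_a$ to a creator at $(t,x)+y_a+\lambda_a(x^1/t,1,0,...,0)$, whose kernels differ from those of $B$ by $O(t^{-1})$. By the equal time Schur bound, the transformed vector differs in norm by $O(t^{-1})$ from $S_t\exp(i\sum(y_a\cdot P_a+\lambda_aK_a))\psi$. The same holds at time $t'$ with $K_a'$. For $|y|,|\lambda|\leq t^{1/2}$, the bounds are polynomial in $y,\lambda$. After cutting off $F$ outside the range of its arguments, its Fourier transform decreases rapidly, and the first claim follows.
\end{proof}

Next we construct symbols which depend only on such conserved quantities. Fix $E\geq m$, a velocity $|v|\leq3/2$ and $0<\eps\leq1/4$. On the ranges of $R$, for $\Hil$ and for $\Hil\otimes\Hil$, the number of points is at most some $N$, and $\sum q_i^0\leq E_0:=2E+2$. Put
\[
\Lambda=8E_0/\eps,\qquad\eta=m/(16\Lambda),\qquad\alpha=m\eta/200,\qquad v_j=v+j\eta\quad(|j\eta|\leq\eps).
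\]
With a Lipschitz step function $\sigma$, equal to $0$ below $-\eta/8$ and to $1$ above $\eta/8$, define
\begin{align*}
y_j&=\sum_iq_i^0\big[(u_i-v_j)_+-(u_i-v)_+\big]-\tfrac12\Lambda(v_j-v)^2,\\
w_j&=\sum_i\sigma(u_i-v_j)(q_i^1-v_jq_i^0)-\tfrac12\Lambda(v_j-v)^2 .
\end{align*}
Call $j$ {\em $\beta$-active} if $y_j\geq\max_ky_k-\beta$. Then
\begin{equation}\label{active}
j\text{ is $4\alpha$-active}\quad\Longrightarrow\quad|v_j-v|<\eps/2\quad\text{and}\quad|u_i-v_j|>\eta/2\ \text{ for all }i .
\end{equation}
Indeed, $|v_j-v|\geq\eps/2$ implies $y_j\leq y_0-E_0\eps/2$. A point within $\eta/2$ of $v_j$ implies $y_{j+1}+y_{j-1}-2y_j\geq m\eta/8-\Lambda\eta^2>8\alpha$.

Let $r_j$ be independent random variables with a smooth density which is positive exactly on $(0,1)$, and put $\Theta_\beta(y):=\Ex\max_j(y_j+\beta r_j)$. This function is smooth and convex, and locally independent of the variables which are not $\beta$-active. For $k\neq l$, the derivative $-\partial_k\partial_l\Theta_\beta\geq0$ is the density of a tie between $k$ and $l$ at the maximum. It has a positive lower bound where both are $\beta/2$-active. We set
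\[
\Theta:=\Theta_{2\alpha},\qquad\pi_j:=\partial_j\Theta_\alpha,\qquad\text{so that }\sum_j\pi_j=1 .
\]
For $F\in\{\Theta,\pi_j\}$, the rows of the Hessian sum to zero. Hence $F''(\xi,\xi)=-\frac12\sum\partial_k\partial_lF\,(\xi_k-\xi_l)^2$, and therefore $|\pi_j''(\xi,\xi)|\leq C\,\Theta''(\xi,\xi)$.

For $\vartheta\geq0$, let $y^\vartheta=y+\vartheta(w-y)$, and define the symbols
\[
F^\vartheta:=F(y^\vartheta)+\nabla F(y^\vartheta)\cdot(w-y^\vartheta).
\]
They do not change if a common constant is added to all $y_j$. Since $\partial_\vartheta F^\vartheta=(1-\vartheta)F''(y^\vartheta)(w-y,w-y)$, we have
\begin{equation}\label{dom}
|\pi_j^\vartheta-\pi_j^0|\leq C\,(\Theta^\vartheta-\Theta^0),\qquad0\leq\vartheta\leq1 .
\end{equation}
Finally, let $\gamma_j$ give the first color to the points with $u_i<v_j$ and the second to the others, and put $J^\vartheta:=\sum_j\gamma_j\pi_j^\vartheta$. On configurations without points in $[v-\eps,v+\eps]$, we have $J^0=\gamma_0$. Symbols and colorings to the right of $S_{t'}$ are always taken at the scale $t'$.

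\begin{lemma}\label{lem:egorov}
There is $\theta>0$ such that for $t\leq t'\leq(1+\theta)t$, $\vartheta=1-t/t'$ and $a\in\{\Theta,J\}$,
\[
\ip{S_t\psi}{S_{t'}a^0\psi'}=\ip{S_t(a^\vartheta)^*\psi}{S_{t'}\psi'}+O(t^{-1}).
\]
\end{lemma}
\begin{proof}
Choose $\theta$ such that $\theta\sup|w-y|\leq\alpha$ and $\rho:=8\theta\leq\eta/(8N+16)$. Divide the axis of $x^1/t$ into cells of length $\rho$. Call a cell occupied if it contains a point of $\psi$ or is not contained in $[-3,3]$. There are finitely many patterns of occupied cells, so by linearity we may fix one. Let the $D_a$ be the maximal runs of occupied cells, enlarged by $\rho/4$ on both sides.

Every block contains points of both $\psi$ and $\psi'$. By \eqref{cluster}, we may thus assume, up to $O(t^{-\infty})$, that all points of $\psi'$ lie in $\bigcup D_a$, and that each bounded $D_a$ contains one of them. Call $j$ free if $v_j$ has distance more than $\eta/4$ from all $D_a$. The bounded $D_a$ have length less than $\eta/8$. So \eqref{active} shows that all indices which are $2\alpha$-active for $y^\vartheta$ at time $t$, or for $y$ at time $t'$, are free. The other indices can be deleted from $\Theta$ and $\pi_j$.

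For free $j$, the coloring $\gamma_j$ is constant on each $D_a$, and $w_j$ is the same function of the $P_a$ at both times. Up to terms independent of $j$, the quantity $t(y_j-w_j)$ equals $t\sum K_a$, summed over the bounded $D_a$ to the right of $v_j$. At time $t'$, the quantity $t'(y_j-w_j)$ likewise equals $t\sum K_a'$. Hence, up to such terms, $y$ at time $t'$ is the same function of $(P_a,K_a')$ as $y^\vartheta$ is of $(P_a,K_a)$. Now Lemma \ref{lem:cons} applies.
\end{proof}

The following operators play the role of the Deift-Simon wave operators \cite{DS}.

\begin{proposition}{\bf(Asymptotic splitting)}\label{prop:W}\\
Let $W_t:\Hil_E\to(\Hil\otimes\Hil)_E$ be the compression of $S_tJ^0R_t$. Then $W_t$ and $W_t^*$ converge strongly as $t\to\infty$. We denote the limits by $W$ and $W^*$.
\end{proposition}
\begin{proof}
For a unit vector $\Psi$ in $\Hil_E$ or $(\Hil\otimes\Hil)_E$, let $z_\Psi(t)={\rm Re}\ip{\Psi}{S_t\Theta^0R_t\Psi}$. These functions are uniformly bounded. With $t,t',\vartheta$ as in Lemma \ref{lem:egorov}, put
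\[
g=(\Theta^\vartheta-\Theta^0+t^{-\kappa})^{1/2},\qquad b_j=(\pi_j^\vartheta-\pi_j^0)/g^2 .
\]
The $b_j$ are bounded by \eqref{dom}. For small $\kappa>0$, Lemma \ref{lem:symb} holds for these symbols with errors $O(t^{-1/2})$. Lemma \ref{lem:egorov} gives
\[
z_\Psi(t')-z_\Psi(t)=\|S_tgR_t\Psi\|^2+O(t^{-\kappa}).
\]
The errors are summable along geometric sequences, so $z_\Psi(t)$ converges. The same lemma gives
\[
\ip{\Phi}{(W_{t'}-W_t)\Psi}=\sum_j\ip{S_t\gamma_j^*b_jgR_t\Phi}{S_tgR_t\Psi}+O(t^{-1/2}).
\]
On the support of $b_j$, there are no points near $v_j$. So the restriction to the coloring $\gamma_j$ is multiplication by a symbol, and forgetting the colors afterwards changes the norm by $O(t^{-\infty})$. Hence the last sum is bounded by $C\|S_tgR_t\Phi\|\,\|S_tgR_t\Psi\|+O(t^{-1/4})$. Summing over geometric steps, we find for all $t''>t$
\[
|\ip{\Phi}{(W_{t''}-W_t)\Psi}|\leq C\big(z_\Phi(t'')-z_\Phi(t)+Ct^{-\kappa}\big)^{1/2}\big(z_\Psi(t'')-z_\Psi(t)+Ct^{-\kappa}\big)^{1/2}+Ct^{-\kappa}.
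\]
Taking the supremum over $\Phi$ or over $\Psi$ finishes the proof.
\end{proof}

We can now construct collision states. Consider the scalar product of two vectors $A_{1,t}\cdots A_{n,t}\Om$. After decomposing the functions $g$ into pieces of small support, \eqref{cluster} leaves only blocks with two elements. So the scalar product converges to that of Fock space.

Let $X_t$ and $X_t'$ be such products of operators, with first velocity components below $v-\eps$ and above $v+\eps$, respectively, and total energy transfer at most $E$. Then
\begin{equation}\label{glue}
W_t^*(X_t\Om\otimes X_t'\Om)=X_tX_t'\Om+O(t^{-\infty}).
\end{equation}
To see this, pair both sides with $\Psi=S_tR_t\Psi$. Configurations with a point in $[v-\eps,v+\eps]$ contribute $O(t^{-\infty})$. On the others, $J^0=\gamma_0$, and the same blocks survive on both sides.

By \eqref{glue}, Proposition \ref{prop:W} and induction on $n$, the vectors $A_{1,t}\cdots A_{n,t}\Om$ converge if the velocity supports have disjoint projections onto the first axis. The corresponding Fock vectors are total, so convergence for all disjoint supports follows from that of the scalar products. We obtain an isometric M{\o}ller operator intertwining the translations, and denote its range by $\out$.

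\section{Completeness of the Collision States}\label{sec:ac}

We prove $\Hil_{E'}\subset\out$ by induction on $E'$, in steps of $m/2$. The claim is trivial for $E'<m$. So assume $\Hil_{E'-m/2}\subset\out$, and let $\Psi\in\Hil_{E'}$ be a unit vector orthogonal to $\out$. We take $E=E'+m$ and aim to show that $\Psi\in\Hil^{(1)}$, which is a contradiction. The first step is that $\Psi$ does not break up on the scale $t$.

\begin{lemma}\label{lem:single}
Let $f_L(x)=\max(-L,\min(x,L))$ and $p_L=\sum_if_L(x_i^1)q_i^1$. Then
\[
\lim_{t\to\infty}t^{-1}\ip{\Psi}{S_t\,p_{2t}R_t\Psi}=\ip{\Psi}{(P^1)^2H^{-1}\Psi}.
\]
\end{lemma}
\begin{proof}
Let $\chi\geq0$ be a symbol which vanishes unless there are points on both sides of $v$ and none in $[v-3\eps,v+3\eps]$. Put $\Xi_t=S_t\gamma_0\chi^2\zeta'(\sum q_i^0)R_t\Psi$, where the cutoff $\zeta'$ equals $1$ on $[0,E']$ and $0$ above $E'+m/2$. By Lemmas \ref{lem:symb} and \ref{lem:egorov},
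\[
\|S_t\chi R_t\Psi\|^2=\ip{\Xi_t}{W\Psi}+o(1).
\]
Both factors of $\Xi_t$ are excited, so $\Xi_t\in\out\otimes\out$ by the induction hypothesis. Let $\Xi$ be a weak limit point. By \eqref{cluster}, it is orthogonal to all collision states with a particle of first velocity component above $v-2\eps$ in the first factor, or below $v+2\eps$ in the second. Thus \eqref{glue} gives $W^*\Xi\in\out$, and we conclude that $S_t\chi R_t\Psi\to0$.

The same holds for symbols $\chi\geq0$ which vanish unless some $|u_i|\geq5/4$. In this case, the bounded family $S_t\chi^2R_t\Psi$ tends weakly to zero, by \eqref{cluster} and the density of polynomial vectors.

Let $h=\sum f_2(u_i)q_i^0$, $p=\sum f_2(u_i)q_i^1=p_{2t}/t$, and $a=p\sum q_i^0-h\sum q_i^1$. If the $u_i$ have diameter at most $\delta$, then $|a|\leq C\delta$. On all other configurations, a suitable finite sum of symbols $\chi$ of the two kinds is at least $1$. Lemma \ref{lem:symb} therefore yields $S_taR_t\Psi\to0$.

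The generator $K$ of the boosts in the first direction satisfies $KS_t\psi=t\,S_t(h-\sum q_i^1)\psi+O(1)$ if all points of $\psi$ have $|u_i|\leq2$. Pairing with polynomial vectors, we see that $S_thR_t\Psi\to P^1\Psi$ weakly. Hence $HS_tpR_t\Psi\to(P^1)^2\Psi$ weakly, and the claim follows by pairing with $H^{-1}\Psi$.
\end{proof}

We next study $\Psi_t=e^{-itH}\Psi$ on a large fixed scale $\ell$. Divide $\Rl^d$ into cubes of side $\ell$, with a uniformly random offset, and let $\gamma$ color each point by its cube. The probability that a block is cut is at most $d$ times its diameter divided by $\ell$. Hence
\begin{equation}\label{cut}
\Ex\,|\ip{S\gamma\psi}{S\gamma\psi'}-\ip{S\psi}{S\psi'}|\leq C/\ell .
\end{equation}
Put $\Phi_t=S\gamma R\Psi_t\in\bigotimes_c(\Hil,\Om)$. This vector has energy at most $E+1$. With a fixed generalized limit for $T\to\infty$, define
\[
\av{X}:={\rm Lim}\ \frac1T\int_0^Tdt\ \Ex\ip{\Phi_t}{X\Phi_t}.
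\]
For $X=QXQ$ on $\Hil$, let $\dG(X)$ be the sum of its copies. At energy $E+1$, its norm is at most $\|X\|(E+1)/m$. We write $\hat P=\dG(P)$ and $\hat H=\dG(H)$.

Applying \eqref{cut} to wave functions in the kernel of $S$, we obtain $\Ex\|e^{-i\tau\hat H}\Phi_t-\Phi_{t+\tau}\|^2\leq C_\tau/\ell$. Consequently, as $\ell\to\infty$, the functional $\av{\cdot}$ becomes invariant under each fixed time translation. Also, by \eqref{cut}, $\av{F(\hat P)}\to\ip{\Psi}{F(P)\Psi}$ for continuous $F$.

The following lemma is a variant of the RAGE theorem. It states that each occupied cube contains a single particle.

\begin{lemma}\label{lem:rage}
For each $\eps>0$, there is a finite set $\Sigma$ of positive eigenvalues of $M$ such that $\limsup_{\ell\to\infty}\av{\dG(Q-1_\Sigma)}\leq\eps$.
\end{lemma}
\begin{proof}
Consider the time mean of $\int dx\,|R^\circ\Psi_t|^2\cdot\#\{(i,j):r<|x_i-x_j|\leq r'\}$. It is bounded, and additive in the interval $(r,r']$. So there is $r$ for which it is less than $\eps$ for all finite $r'$. Up to a mean square error $C\eps$, uniformly in $\ell$, we may thus replace $\Phi_t$ by the vector $\Phi_t'$ obtained from those configurations in which points of equal color have distance at most $r$.

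Let $S^r$ be the restriction of $S^\circ$ to non-empty configurations of diameter at most $r$. Writing $\zeta(H)=\int d\tau\,\hat\zeta(\tau)e^{i\tau H}$ for the cutoff in \eqref{R}, put
\[
Z=\int d\tau\,|\hat\zeta(\tau)|\,e^{i\tau H}S^rS^{r*}e^{-i\tau H},\qquad\K=Z(Z+\eps)^{-1}.
\]
The part of $\Phi_t'$ in which the factor $c$ is excited has the form $(Z^{1/2}\otimes1)\Xi_c$. Here $\|\Xi_c\|^2$ is bounded by a constant times the integral of $|R^\circ\Psi_t|^2$ over the configurations meeting the cube $c$. Hence $\sum_c\|\Xi_c\|^2\leq C$, with $C$ independent of $r$. As $Z(Q-\K)\leq\eps$, it follows that $\av{\dG(Q-\K)}\leq C\eps$.

Let $\bar\K$ be the time average of $\K$ with a probability density whose Fourier transform is supported in $[-\delta,\delta]$. Then $0\leq\bar\K\leq Q$, and $\limsup_\ell\av{\dG(Q-\bar\K)}\leq C\eps$ by asymptotic time invariance. The operator $\bar\K$ acts within a bounded energy range and commutes with the spatial momentum, so it changes the mass by at most $C\delta$. With $Q'=Q-1_\Sigma$, this gives
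\[
\|Q'\bar\K Q'\|\leq C\eps^{-1}\sup_\Delta\|1_{\Delta\setminus\Sigma}S^r\|^2,
\]
where $\Delta$ runs through the intervals of length $C\delta$.

By the Schur test, $\|1_{\Delta\setminus\Sigma}S^r\|^2\leq C_r\sup\int dx\,|\ip{\xi}{1_{\Delta\setminus\Sigma}U(x)\xi'}|$. The supremum is over the compact set of vectors $\xi,\xi'$ of the form $B_1B_2(z_2)\cdots B_n(z_n)\Om$, $|z_i|\leq r$. The integrand decreases rapidly, uniformly in $\Delta$ and $\Sigma$. Indeed, $x^jHU(x)$ is the commutator of $U(x)$ with a boost generator, the boosts commute with $M$, and $\xi,\xi'\perp\Om$ are smooth vectors of bounded energy. For large $\Sigma$ and small $\delta$, the integrand is also uniformly small. So we can achieve $\|Q'\bar\K Q'\|\leq\eps$. Then
\[
Q'\leq2(Q-\bar\K)Q'(Q-\bar\K)+2\bar\K Q'\bar\K\leq2(Q-\bar\K)+2\eps Q ,
\]
which proves the claim with $C\eps$ in place of $\eps$.
\end{proof}

\begin{lemma}{\bf(Virial identity)}\label{lem:virial}\quad
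$\lim_{\ell\to\infty}\av{\dG((P^1)^2H^{-1})}=\ip{\Psi}{(P^1)^2H^{-1}\Psi}$.
\end{lemma}
\begin{proof}
Consider the forms $D_L(\psi,\psi')=\ip{S\psi}{Sp_L\psi'}-\ip{Sp_L\psi}{S\psi'}$. By momentum conservation, a constant may be subtracted from $f_L$ in each block. Hence $D_L$ is bounded uniformly in $L$, and converges to a form $D$ which is invariant under spatial translations. As in \eqref{cut}, $\Ex|D(\gamma\psi,\gamma\psi')-D(\psi,\psi')|\leq C/\ell$.

The form $D$ vanishes if both arguments lie in the kernel of $S$. Using a right inverse of $S$ for a sufficiently large energy, we deduce that on bounded sets,
\begin{equation}\label{null}
|D(\psi,\psi')|\leq C(\|S\psi\|+\|S\psi'\|).
\end{equation}
For a path $\psi_t$, put $\nabla\psi=\dot\psi+i\sum q_i^0\psi$. Then $\frac{d}{dt}D(\psi,\psi')=D(\nabla\psi,\psi')+D(\psi,\nabla\psi')$. If $S\psi_t$ solves the Schr\"odinger equation, then $S\nabla\psi=0$ and
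\begin{equation}\label{deriv}
\frac{d}{dt}\ip{S\psi}{Sp_L\psi}=D_L(\psi,\nabla\psi).
\end{equation}
We evaluate the time mean of $D(\psi,\nabla\psi)$ for $\psi_t=R\Psi_t$ in two ways.

First, $T^{-1}\int_0^TD(\psi,\nabla\psi)\,dt-T^{-1}\ip{\Psi}{S_Tp_{2T}R_T\Psi}\to0$. Both terms are uniformly bounded sesquilinear forms in $\Psi$, so we may take a polynomial vector as the left argument. For such a vector, the claim follows from the polarized form of \eqref{deriv}: by \eqref{cluster}, the term at time zero and the contribution of $p_L-p_{2T}$ at time $T$ are bounded uniformly in $L\geq2T$. By Lemma \ref{lem:single}, the time mean is thus $\ip{\Psi}{(P^1)^2H^{-1}\Psi}$.

Second, let $R'$ be the right inverse for the energy $E+1$, and let $A_L$ be the compression of $Sp_LR'$ to $\Hil_{E+1}$. By \eqref{deriv}, $i[H,A_L]$ converges weakly to a bounded operator $\Pi=Q\Pi Q$ commuting with the spatial momentum. For fixed $t$ and $0\leq s\leq\tau$, put $\tilde\psi_s=R'e^{-is\hat H}\Phi_t$ and $\nu_s=\gamma\psi_{t+s}-\tilde\psi_s$. These paths and their derivatives stay in a bounded set independent of $\tau$ and $\ell$. We have
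\[
D(\gamma\psi,\gamma\nabla\psi)-D(\tilde\psi,\nabla\tilde\psi)=D(\nu,\gamma\nabla\psi)-D(\nabla\tilde\psi,\nu)+\frac{d}{ds}D(\tilde\psi,\nu).
\]
By \eqref{cut} and \eqref{null}, the mean of the right hand side over $s$ and the offset is at most $C/\tau+C_\tau\ell^{-1/2}$. Furthermore, $D(\tilde\psi,\nabla\tilde\psi)$ is the expectation value of $\dG(\Pi)$ in $e^{-is\hat H}\Phi_t$. So the time mean also equals $\lim_\ell\av{\dG(\Pi)}$.

It remains to replace $\Pi$ by $(P^1)^2H^{-1}$. By Lemma \ref{lem:rage}, it suffices to consider $1_{\{\mu\}}\Pi1_{\{\mu'\}}$ for eigenvalues $\mu,\mu'$. For $\mu\neq\mu'$, its energy transfer stays away from zero, and its contribution vanishes by asymptotic time invariance. For $\mu=\mu'$, we may replace $H$ in $i[H,A_L]$ by $\omega_\mu(\mathbf P)$, cut off at large momenta. For spatial $a$, the operators $U(a)A_LU(-a)-A_L$ are bounded by $C|a|$ and tend strongly to $-a^1P^1$. By Fourier transformation, $i[\omega_\mu(\mathbf P),A_L]\to P^1\partial_1\omega_\mu(\mathbf P)$, which is $(P^1)^2H^{-1}$ on the mass shell.
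\end{proof}

\noindent{\em Proof of Theorem \ref{thm:general}:} Lemma \ref{lem:virial} holds for each spatial direction. Let $H_c$ and $V_c$ denote the energy and velocity of an excited factor, and $\hat V$ the total velocity. Then
\[
\sum_cH_c|V_c-\hat V|^2=\dG(\mathbf P^2H^{-1})-\hat{\mathbf P}^2\hat H^{-1},
\]
and the mean $\av{\cdot}$ of this positive operator tends to zero. Hence the difference between the total mass and the sum of the masses of the factors tends to zero in probability. Let $\eps,\Sigma$ be as in Lemma \ref{lem:rage}, and let $\Sigma'$ be the finite set of sums of at most $(E+1)/m$ elements of $\Sigma$. Letting $\ell\to\infty$, we get $\|\Psi-1_{\Sigma'}\Psi\|^2\leq\eps$. As $\eps$ was arbitrary, $\Psi\in\Hil^{(1)}\subset\out$. This contradiction completes the induction.\hfill$\square$

\section{The Model and Its Correlation Estimates}\label{sec:model}

We now turn to $\phi^4_3$. From here on, $\phi$ denotes the Euclidean field, $x_0$ is Euclidean time, and $\eps$ is the lattice spacing. On the torus $(\eps\mathbb{Z}/L\mathbb{Z})^3$, with $\eps^{-1}$ a power of $2$, $L$ even, and $\ip fg=\eps^3\sum fg$, consider the probability measure
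\[
d\mu\propto\exp\Big(-\tfrac12\|\nabla\phi\|^2-\tfrac\lambda4\ip{1}{\phi^4}-\tfrac12(m_0^2+a_\eps)\|\phi\|^2\Big)\,d\phi .
\]
Here $\lambda>0$ and $m_0^2$ are fixed, and $a_\eps$ is the usual mass counterterm of second order \cite{BFS}. Let $G$ be the two-point function. We consider a sequence $(\eps,L)\to(0,\infty)$ such that
\begin{itemize}
\item[B1)] the susceptibility is bounded, $\|G\|_1\leq\chi<\infty$,
\item[B2)] the moments converge to the Schwinger functions of a Wightman theory.
\end{itemize}
Both conditions are known at weak coupling. For B1), see \cite{BFS,BD}. The lattice measures converge at fixed $L$ \cite{Pa,HM}, and the infinite volume limit satisfies the Osterwalder-Schrader axioms \cite{FO,MS}; for periodic boxes, see \cite{DHYZ}. A diagonal sequence therefore satisfies B2).

\begin{theorem}{\bf(Asymptotic completeness of $\phi^4_3$)}\label{thm:model}\\
Under the conditions B1) and B2), the limit theory satisfies A1)--A3). It is therefore asymptotically complete, and its S-matrix is unitary. In particular, this holds for $\phi^4_3$ at sufficiently weak coupling.
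\end{theorem}

All constants below are uniform along the sequence. For functions $V\geq0$ and $h$, let $d\mu_{V,h}\propto\exp(\ip h\phi-\frac12\ip{\phi}{V\phi})\,d\mu$, and let $G_V$ be the two-point function of $\mu_{V,0}$. We use three known facts.

First, by the inequalities of FKG, Griffiths, and Ding, Song and Sun (\cite{DSS}, see \cite{BD} for $\phi^4$),
\begin{equation}\label{DSS}
0\leq\Cov_{V,h}(\phi_x,\phi_y)\leq G_V(x,y)\leq G_{V'}(x,y),\qquad 0\leq V'\leq V .
\end{equation}
The bound persists if $\mu_{V,h}$ is conditioned on the field on some set of sites.

Second, Gaussian domination \cite{FSS} states that $\Ex e^{\ip{\nabla u}{\nabla\phi}}\leq e^{\|\nabla u\|^2/2}$. By \eqref{DSS}, also $\Ex e^{\phi(u)}\leq e^{\chi\|u\|^2/2}$. Writing $f=(1-\Delta)u$, we obtain
\begin{equation}\label{subG}
\Ex\,e^{\phi(f)}\leq\exp\big(C\ip{f}{(1-\Delta)^{-1}f}\big).
\end{equation}
In particular, $\|G\|_p\leq C$ for $2\leq p<3$, by the Hausdorff-Young inequality.

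Third, the bound of Brydges, Fr\"ohlich and Sokal (\cite{BFS}, see \cite{BD} for the argument on tori) states that at unit mass and small $\lambda$, the two-point function differs from the free one by $O(\lambda^2)$ in $L^1$, uniformly in $\eps$. A large constant $V=s$ corresponds to a renormalized mass $m_s$ with $m_s^2=s+O(\sqrt s)$, and scaling gives $\|G_s-(m_s^2-\Delta)^{-1}\|_1\leq Cs^{-2}$. For $s\geq\eps^{-2}$, we use instead that $G_s\leq(s/2-\Delta)^{-1}$ pointwise, by Griffiths' inequality. The second moment of these free kernels is $O(s^{-2})$. Hence
\begin{equation}\label{tail}
\|G_s\|_1\leq\frac{C}{1+s},\qquad\|1_{|x|\geq w}\,G_s\|_1\leq\frac{C}{(1+s)^2w^2},\qquad s\geq0,\quad0<w\leq1 .
\end{equation}

To {\em observe} the field in regions $A_s$ means to record $dY_s=1_{A_s}(\phi\,ds+dW_s)$, where $W$ is an independent Brownian motion which is white in space. Given the record up to time $s$, the field has the law $\mu_{V,Y_s}$ with $V=\int_0^s1_{A_{s'}}ds'$. We mark the corresponding conditional quantities by an index $s$. The standard filtering equation reads
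\begin{equation}\label{filter}
d\,\Ex_sF=\ip{1_{A_s}\Cov_s(F,\phi)}{dB_s},
\end{equation}
where the innovation $dB_s=dY_s-1_{A_s}\Ex_s\phi\,ds$ is a Brownian motion on $A_s$.

We need a smooth variant of Simon's inequality \cite{Si}.

\begin{lemma}\label{lem:simon}
For $V,V'\geq0$, there holds $G_V\leq G_{V+V'}+G_{V+V'}V'G_V$ in the sense of kernels.
\end{lemma}
\begin{proof}
Starting from $\mu_{V,0}$, observe the field with total strength $V'$, and let $Y$ be the result. Then $G_V(x,y)=\Ex\,\Cov(\phi_x,\phi_y|Y)+\Cov(n_x,\phi_y)$, where $n_x(\phi)=\Ex[\,\Ex[\phi_x|Y]\,|\phi]$. By \eqref{DSS}, the first term is at most $G_{V+V'}(x,y)$, and $(G_{V+V'}V'\phi)_x-n_x$ is an increasing function of $\phi$. The FKG inequality bounds the second term.
\end{proof}

\begin{lemma}{\bf(Screening)}\label{lem:screen}\\
Let $A,A'$ be sets at distance at least $1$, and let $g$ be the operator norm of $G$ between their $\frac14$-neighborhoods. Consider $\mu_{V,h}$, possibly conditioned on some sites, with $V\geq\tau\geq0$ on the $\frac12$-neighborhood of $A$. For every square integrable function $F$ of $\phi|_{A'}$,
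\[
\Var\big(\Ex[F\,|\,\phi|_A]\big)\leq C\,g^{1/5}(1+\tau)^{-1/4}\,\Var F .
\]
\end{lemma}
\begin{proof}
Let $A_s,A_s'$ be the neighborhoods of $A,A'$ of radius $\frac14(1+s)^{-1/8}$. Observing in $A_s$ for all $s$ reveals $\phi|_A$. By \eqref{filter}, the left hand side is therefore at most $\int_0^\infty ds\,\Ex\|1_{A_s}\Cov_s(F,\phi)\|^2$. Fix $s$ and a unit vector $u$ supported in $A_s$, and continue by observing in $A'_{s'}$, $0\leq s'<\infty$. This reveals $F$, so \eqref{filter} and \eqref{DSS} give
\[
|\Cov_s(F,\phi(u))|^2\leq\Var_sF\int_0^\infty ds'\,k(s,s')^2,\qquad k(s,s'):=\|1_{A'_{s'}}G_{\tilde V}1_{A_s}\|,
\]
where $\tilde V$ is the mass accumulated up to $(s,s')$.

Put $\sigma_1=1+\tau+s$, $\sigma_2=1+s'$, $D_1=A_s$ and $D_2=A'_{s'}$. By construction, $\tilde V\geq s_i$ on a neighborhood of $D_i$ of radius $c\sigma_i^{-1/8}$, for some $s_i\geq0$ with $1+s_i$ comparable to $\sigma_i$. Apply Lemma \ref{lem:simon} with $V'=(s_i-\tilde V)_+$. By \eqref{tail},
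\[
1_{D_i}G_{\tilde V}\leq1_{D_i}G_{s_i}+T_iG_{\tilde V},\qquad T_i=1_{D_i}G_{s_i}V',\qquad\|T_i\|\leq C\sigma_i^{-3/4}.
\]
In particular, $\|1_{D_i}G_{\tilde V}\|\leq C\sigma_i^{-3/4}$. We use the displayed inequality for the larger of the $\sigma_i$, together with $\|1_{D_1}G_{s_i}1_{D_2}\|\leq C\sigma_i^{-2}$, and this consequence for the smaller one. This gives $k\leq C(\sigma_1\sigma_2)^{-3/4}$. Since also $k\leq g$, we get $k^2\leq Cg^{1/5}(\sigma_1\sigma_2)^{-27/20}$. Integration over $s$ and $s'$ finishes the proof.
\end{proof}

The sum of $G$ over a plane decreases with the distance of the plane from the origin \cite{MMS}. So B1) gives $g\leq C/r$ for $A=\{|x_0|=a\}$ and $A'=\{|x_0|=a+r\}$. For large $r$, the maximal correlation between these sets is thus at most $\frac12$. The fields on the sets $\{|x_0|=a\}$ form a Markov chain, so the maximal correlation decays exponentially in $r$. It follows that $\|e^{c|x|}G\|_1\leq C$. Inserting this into Lemma \ref{lem:screen}, we find
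\begin{equation}\label{mix}
|\Cov(F,F')|\leq Ce^{-cr}\|F\|_2\|F'\|_2
\end{equation}
for functions of the field on any two sets at distance $r$, also under conditioning. In particular, the limit theory has a unique vacuum and satisfies A2).

Let $\kappa$ denote joint cumulants, and let $\Lambda$ be the slab $\{0\leq x_0<2\}$. Consider families $X=(X_j)$ of functions of $\phi$ and $W$ in $\Lambda$, indexed by the spatial points $j$ with integer coordinates. For fixed $N$, put
\[
|X|:=\sup_j\ \inf\sum_{r\geq1}r^{4N}\|X_{j,r}\|_{4N}.
\]
The infimum is over all decompositions $X_j=\sum_rX_{j,r}$ in which $X_{j,r}$ depends only on the variables within spatial distance $r$ of $j$.

\begin{lemma}\label{lem:bessel}
For $n\leq N$, $\ \sum_{j_1,...,j_n}|\kappa(F,X^1_{j_1},...,X^n_{j_n})|^2\leq C_N\|F\|_2^2\,\prod_i|X^i|^2$.
\end{lemma}
\begin{proof}
The cumulant is the scalar product of $F$ with the connected product of the $X^i_{j_i}$, defined as in Section \ref{sec:crit}. The Gram matrix of these products is again a sum of products of blocks, each meeting both sides. By \eqref{mix}, the cumulant of a block decays exponentially once its diameter exceeds a multiple of the largest radius $r$ involved. The Schur test gives the claim.
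\end{proof}

\section{Verification of the Criterion}\label{sec:ver}

We write $\Ex^{t}$ for the conditional expectation given the field on the plane $x_0=t$. The following inequality is a lattice version of A3).

\begin{proposition}{\bf(Control by finitely many cumulants)}\label{prop:cum}\\
For each $\delta>0$, there are a constant $C$ and finitely many tuples $(f_1,...,f_n)$, $n\geq0$, of test functions with disjoint time supports in $(0,2)$, with the following property. Far enough along the sequence, every square integrable function $F$ of the field at time zero satisfies
\[
\|\Ex^1F\|_2^2\leq\delta\|F\|_2^2+C\sum_{(f_1,...,f_n)}\ \sum_{j_1,...,j_n}\big|\kappa\big(F,\phi(f_1(\cdot-j_1)),...,\phi(f_n(\cdot-j_n))\big)\big|^2 .
\]
\end{proposition}

For the proof, we observe the field in the fixed region $\Lambda$. Put $\mathsf m_s=1_\Lambda\Ex_s\phi$ and $\Cv_s=1_\Lambda\Cov_s(\phi,\phi)1_\Lambda$. Given a unit cube $b\subset\Lambda$, let $\Lambda_r$ be the union of the unit cubes of $\Lambda$ within distance $r$ of $b$, and let $\mathsf m_s^r$ be the conditional mean given only $Y_s|_{\Lambda_r}$. Finally, let $P_\eta$ denote averaging over the cubes of dyadic side $\eta\geq\eps$. The next lemma states that distant regions and high frequencies are irrelevant. It is proven in the appendix.

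\begin{lemma}\label{lem:tech}
Uniformly in $b$, in $s$ in bounded intervals, and along the sequence, there holds:
\begin{itemize}
\item[a)] $\Ex\|1_b(\mathsf m_s-\mathsf m_s^r)\|^2\leq Ce^{-cr}$.
\item[b)] For fixed $r$ and bounded $f$ supported in $b$, $\ \ip{f}{\mathsf m_s^r}-\Ex[\phi(f)\,|\,P_\eta Y_s|_{\Lambda_r}]\to0$ in $L^2$ as $\eta\to0$.
\item[c)] $\Ex\|(1-P_\eta)1_b\,\Cv_s\|\to0$ as $\eta\to0$.
\end{itemize}
\end{lemma}

\noindent{\em Proof of Proposition \ref{prop:cum}:} We may take $F$ real and bounded. Below, finitely many approximations are made. Each is chosen after the preceding ones, and so as to cost an arbitrarily small multiple of $\|F\|_2^2$.

{\em Step 1: Replacing the field by its observation.} Apply Lemma \ref{lem:screen} to the law of $\phi$ given $Y_\tau$, with $A,A'$ the planes at times $1$ and $0$. With $F_\tau:=\Ex_\tau F$, this gives
\[
\|\Ex^1F\|_2^2\leq\|F_\tau\|_2^2+C(1+\tau)^{-1/4}\|F\|_2^2 .
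\]
We fix a large $\tau$.

{\em Step 2: Bounding the degree.} The equation $dY_s=\mathsf m_s(Y_s)ds+dB_s$ has a Lipschitz drift, whose derivative $\Cv_s$ has norm at most $\chi$. So $F_\tau$ is a function of the Brownian motion $B$. As in \cite{MiSh}, we estimate its Malliavin derivative $Z_s=D_sF_\tau$. It solves
\begin{equation}\label{Z}
Z_s=1_\Lambda\Cov_\tau(F,\phi)+\int_s^\tau ds'\,\Cv_{s'}Z_{s'},
\end{equation}
and hence $\|Z_s\|^2\leq\chi e^{2\chi\tau}\Var_\tau F$. The components $F^{(n)}$ of $F_\tau$ in the Wiener chaos of $B$ therefore satisfy $\sum_nn\|F^{(n)}\|_2^2=\Ex\int_0^\tau\|Z_s\|^2ds\leq C_\tau\|F\|_2^2$. For large $N$, we may replace $F_\tau$ by $F'=\sum_{n\leq N}F^{(n)}$.

{\em Step 3: Removing high frequencies.} Let $\mathsf P$ be the product of $P_\eta$ with averaging over the $s$-intervals of length $\eta\tau$. The squared distance of $F'$ from the functions of $\mathsf P\,dB$ is at most $\Ex\|(1-\mathsf P)DF'\|^2$. By \eqref{Z}, $Z_s$ is Lipschitz in $s$, so the averaging in $s$ costs at most $C_\tau\eta^2\|F\|_2^2$.

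It remains to estimate $u_s=(1-P_\eta)D_sF'$. This is a vector valued polynomial of degree less than $N$, so by hypercontractivity, $(\Ex\|1_bu_s\|^4)^{1/2}\leq C_N\Ex\|1_bu_s\|^2$. The norms $k_{bb'}=\|(1-P_\eta)1_b\Cv_{s'}1_{b'}\|$ are at most $Ce^{-c\,{\rm dist}(b,b')}$, and tend to zero in mean by Lemma \ref{lem:tech} c). H\"older's inequality gives
\[
\Ex\ip{u_s}{\Cv_{s'}u_s}\leq\sum_{b,b'}\Ex\big[k_{bb'}\|1_bu_s\|\,\|1_{b'}u_s\|\big]\leq o(1)\,\Ex\|u_s\|^2\qquad(\eta\to0).
\]
Now $\Ex\|u_s\|^2=\Ex\ip{u_s}{Z_s}$. We insert \eqref{Z}, and use $|\Cov_\tau(F,\phi(u_s))|^2\leq\Var_\tau F\,\ip{u_s}{\Cv_\tau u_s}$ and $\Cv_{s'}^2\leq\chi\Cv_{s'}$. This yields $\Ex\|u_s\|^2\leq o(1)\|F\|_2^2$.

We fix a small $\eta$. The range of $\mathsf P$ has an orthonormal basis consisting of the integer translates of finitely many normalized indicator functions $h$. The variables $B(h)=\int\ip{h_s}{dB_s}$ are independent standard Gaussians, so their connected products are Hermite polynomials. Up to the errors made so far, $\|F_\tau\|_2^2$ is thus bounded by
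\begin{equation}\label{chaos}
\sum_{n\leq N}\ \sum_{h_1,...,h_n}|\kappa(F,B(h_1),...,B(h_n))|^2 .
\end{equation}

{\em Step 4: Passing to polynomials.} By Lemma \ref{lem:bessel}, the families $B(h)=\int\ip{h_s}{dY_s-\mathsf m_sds}$ in \eqref{chaos} may be approximated in the norm $|\cdot|$. The smeared conditional means are bounded in every $L^p$ by \eqref{subG}, so for them $L^2$-estimates suffice, by interpolation.

Lemma \ref{lem:tech} a) allows us to replace $\mathsf m$ by $\mathsf m^r$, with $r$ fixed and large. The $s$-integral can be replaced by a Riemann sum over positive times, since $\ip f{\mathsf m^r_s}$ is uniformly continuous in $L^2$ by \eqref{filter}. By part b), each term of this sum is close to a conditional expectation given finitely many cube averages of $Y_s$. By B2) and \eqref{subG}, the joint laws of the cube averages of $\phi$ converge, with uniformly Gaussian tails. The conditional expectation is a quotient of Gaussian convolutions, and so converges locally uniformly. Since polynomials are dense in $L^{4N}$ of the limit law, it can be replaced by a polynomial which is fixed along the sequence.

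So each $B(h)$ is replaced by a translate of one of finitely many polynomials in cube averages of $\phi$ and $W$. We expand the cumulants of products by the Leonov-Shiryaev formula \cite{LS}. The block containing $F$ cannot contain $W$, which is independent of $\phi$. The other blocks decay exponentially, and the partition connects all arguments. By the Schur test, \eqref{chaos} is thus bounded by a multiple of a similar sum of the $|\kappa(F,\phi(1_{e_1}),...,\phi(1_{e_n}))|^2$. Here $n$ is bounded, and the $e_i\subset\Lambda$ are cubes of a fixed size.

{\em Step 5: Separating the times.} Cut each cube into $k$ layers in the time direction. By \eqref{subG}, the field smeared over a layer has norm $|\cdot|$ at most $C/k$. The $O(k^{n-1})$ terms in which two layers lie in the same time interval therefore contribute $O(1/k)\|F\|_2$ to the $\ell^2$-norm, by Lemma \ref{lem:bessel}. In the remaining terms, we approximate the indicator functions in $L^2$ by test functions supported inside the layers.\hfill$\square$

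\medskip
\noindent{\em Proof of Theorem \ref{thm:model}:} Let $F$ be a polynomial in fields smeared at negative times, and $\Psi\in\Hil$ the vector associated with its reflection \cite{OS}. By the Markov property, the expectation of $F$ times its reflection is the squared norm of the conditional expectation of $F$ given the two planes $x_0=0$ and $x_0=L/2$. By the conditional form of \eqref{mix}, this conditional expectation differs from $\Ex^0F$ by $o(1)$ in $L^2$. The same applies at time $1$. Hence
\[
\|\Ex^0F\|_2\to\|\Psi\|,\qquad\|\Ex^1\Ex^0F\|_2\to\|e^{-H}\Psi\| .
\]
We apply Proposition \ref{prop:cum} to $\Ex^0F$. In the cumulants, $\Ex^0F$ may be replaced by $F$ up to $o(1)$, by the Markov property and Lemma \ref{lem:bessel}. By \eqref{mix}, the sums then converge term by term. We obtain
\begin{equation}\label{cont}
\|e^{-H}\Psi\|^2\leq\delta\|\Psi\|^2+C\sum_{(f_1,...,f_n)}\ \sum_{j\in\mathbb{Z}^{2n}}|\ip{\Om_f(j)}{\Psi}|^2,
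\end{equation}
where $\Om_f(x)$ is the vector associated with the connected product of the $\phi(f_i(\cdot-x_i))$.

Order the $f_i$ by their time supports, and consider the product of their Fourier-Laplace transforms. On the cone where all partial sums $q^0_k+...+q^0_n$ are non-negative, it coincides with the Fourier transform of a Schwartz function $g$ \cite{OS}. Every term of the connected product has its momenta in this cone. Hence $\Om_f(x)$ is the connected vector of $n$ Wightman fields, smeared with $g$ and translated by $x_1,...,x_n$. By Sobolev's inequality, the sum over $j$ in \eqref{cont} is bounded by finitely many integrals over $x$, formed with derivatives of $g$. These are bounded quadratic forms in $\Psi$, so \eqref{cont} extends to all of $\Hil$. They are also continuous in $g$. At the cost of another term $\delta\|\Psi\|^2$, the kernels can therefore be replaced by finite sums of products.

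For $\Psi\in\Hil_E$, the left hand side of \eqref{cont} is at least $e^{-2E}\|\Psi\|^2$. Choosing $\delta=e^{-2E}/4$ yields A3), and Theorem \ref{thm:general} applies.\hfill$\square$

\section{Conclusions}\label{sec:con}

We have shown that the three-dimensional $\phi^4$ model has a complete particle interpretation, without computing any of its collision states. The proof separates two questions. The first, whether states of bounded energy consist of finitely many locally created pieces, is a static one, and was answered in the Euclidean theory. The second, whether these pieces eventually resolve into stable particles, was answered using only locality, the mass gap and Poincar\'e invariance.

Two limitations should be noted. The argument does not determine the particle spectrum. In particular, it does not exclude heavy stable particles embedded in the continuum, which are included in $\Hil^{(1)}$ if they exist. Furthermore, beyond weak coupling, the relativistic invariance of the continuum limit enters as the assumption B2).

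Condition A3) is expected to fail when the vacuum sector contains pairs of solitons, or of charges which the field cannot create separately. Such theories require a version of the criterion for charged fields. On the other hand, Theorem \ref{thm:general} is not restricted in the dimension. For a massive scalar Wightman theory in four dimensions, asymptotic completeness would follow from the inequality \eqref{A3} as well.

\appendix
\section{Proof of Lemma \ref{lem:tech}}

a) Observe first in $\Lambda_r$, and then in $\Lambda\setminus\Lambda_r$. By \eqref{filter} and \eqref{DSS}, the quantity in question is at most $s\|1_{|x|\geq r-1}G\|_2^2$. This decays exponentially, by interpolation between $\|e^{c|x|}G\|_1\leq C$ and $\|G\|_{5/2}\leq C$. For later use, we note that the martingales $\mathsf m_s^r(x)$ have quadratic variation at most $s\|G\|_2^2$. Hence $\Ex\|1_b\mathsf m_s^r\|^4\leq C$.

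b) All fields are now restricted to $\Lambda_r$. Let $\varrho$ be the law of $W_s$. For a function $F$ of $\phi$ with $|F|\leq1$, put
\[
\mathcal L_F(Y)=\int d\mu\,F\,e^{\ip\phi Y-s\|\phi\|^2/2},\qquad\mathcal L_F^\eta=\Ex_\varrho[\mathcal L_F|P_\eta Y].
\]
Then $Y_s$ has the law $\mathcal L_1\varrho$, and $\Ex[F|Y_s]=\mathcal L_F/\mathcal L_1$. We claim that
\begin{equation}\label{TV}
\sup_{|F|\leq1}\|\mathcal L_F-\mathcal L_F^\eta\|_{L^1(\varrho)}\to0\qquad(\eta\to0).
\end{equation}
With an independent copy $\phi'$ of $\phi$, Gaussian integration gives
\begin{equation}\label{replica}
\|\mathcal L_F-\mathcal L_F^\eta\|^2_{L^2(\varrho)}=\Ex\Big[F(\phi)F(\phi')\big(e^{s\ip{\phi}{\phi'}}-e^{s\ip{\phi}{P_\eta\phi'}}\big)\Big].
\end{equation}
Let $T$ be the compression of $(1-\Delta)^{-1}$ to $\Lambda_r$. As $(1+k^2)^{-2}$ is integrable in three dimensions, the Hilbert-Schmidt norm of $(1-P_\eta)T$ tends to zero uniformly. So $\ip{\phi}{(1-P_\eta)\phi'}\to0$ in $L^2$. Applying \eqref{subG} to $\phi'$, linearizing the resulting square by a Gaussian integral, and applying \eqref{subG} to $\phi$, we also get
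\[
\Ex\,e^{a\ip{\phi}{P\phi'}}\leq\det\big(1-Ca^2(PTP)^2\big)^{-1/2}
\]
for projections $P$ with $Ca^2\|PTP\|^2<1$. Fix $\eta_0$ such that this is at most $2$ for $a=4s$ and all $P\leq1-P_{\eta_0}$. If $F$ is supported in $\{\|P_{\eta_0}\phi\|\leq K\}$, both exponentials in \eqref{replica} are bounded in $L^4$ on the relevant set, and \eqref{replica} tends to zero. The rest of $F$ contributes at most $2\mu(\|P_{\eta_0}\phi\|>K)$ to \eqref{TV}, which is small for large $K$. This proves \eqref{TV}.

The $L^1$-distance between $\Ex[F|Y_s]$ and $\Ex[F|P_\eta Y_s]$ is at most $\|\mathcal L_F-\mathcal L_F^\eta\|_1+\|\mathcal L_1-\mathcal L_1^\eta\|_1$. Claim b) follows by truncating $\phi(f)$.

c) Let $u$ be a unit vector in the range of $1-P_\eta$, pointing in the direction of $(1-P_\eta)1_b\mathsf m_s^r$, and put $\xi=\ip{u}{Y_{s+1}-Y_s}$. Then $\Ex\,\xi=\Ex\|(1-P_\eta)1_b\mathsf m_s^r\|$ and $\Ex\,\xi^2\leq C$. The path of $Y$ up to time $s+1$ has the density $\mathcal L_1(Y_{s+1})$ with respect to Wiener measure. If this density is replaced by $\mathcal L_1^\eta$, then $\xi$ becomes a standard Gaussian. So \eqref{TV}, at time $s+1$, implies $\Ex\,\xi\to0$. Together with the fourth moment bound, part a) and \eqref{filter}, we obtain
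\[
\int_0^sds'\ \Ex\|(1-P_\eta)1_b\Cv_{s'}\|_{\rm HS}^2=\Ex\|(1-P_\eta)1_b\mathsf m_s\|^2\to0 .
\]
Finally, $\|\Cv_s-\Ex_s\Cv_{s'}\|\leq\chi^2(s'-s)$ for $s'>s$, again by \eqref{filter}. Averaging over $s'$ in a short interval gives c).\hfill$\square$

\end{document}
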